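\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\announcedname}{}
\newtheorem*{announcedinner}{\announcedname}
\newenvironment{announced}[1]
{\renewcommand{\announcedname}{#1}\begin{announcedinner}}
{\end{announcedinner}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Invariant densities of $C^1$ expanding maps]{Almost every $C^1$ expanding map of the torus has an invariant density}
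\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37C40, 37C20; Secondary 28C10, 37A25, 37D20}
\keywords{Expanding map, absolutely continuous invariant measure, Haar null, prevalent, transfer operator}

\begin{abstract}
By the theorem of Krzy\.zewski and Szlenk, every $C^2$ expanding map preserves a probability measure equivalent to volume. By the theorems of Quas, and of Avila and Bochi, a Baire generic $C^1$ expanding map preserves no absolutely continuous probability measure. We determine which of the two behaviours is typical in the measure theoretic sense. Outside a Haar null set, every $C^1$ expanding map of a torus of any dimension has a unique invariant probability density. This density is square integrable and positive almost everywhere, and H\"older densities converge to it faster than any power of the time. We also show that adding almost any $C^\infty$ function to an arbitrary $C^1$ map produces these properties, whenever the sum is expanding. Thus the classical $C^1$ counterexamples, although comeagre, form a Haar null set.
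\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Expanding maps are the basic examples of chaotic systems whose statistical behaviour can be described completely, provided that they are smooth enough. Let $\T^d=\R^d/\Z^d$. A $C^1$ map $f:\T^d\to\T^d$ is \emph{expanding} if for some smooth Riemannian metric and some $\lambda>1$ we have $\|Df(v)\|\ge\lambda\|v\|$ for every tangent vector $v$.

\begin{theorem}[Krzy\.zewski, Szlenk, \cite{KS}]\label{t:KS}
Every $C^2$ expanding map has a unique absolutely continuous invariant probability measure. This measure is mixing and equivalent to Lebesgue measure.
\end{theorem}

It is enough to assume that the derivative is Dini continuous, see Fan and Jiang \cite{FJ}. Mere continuity is not enough. G\'ora and Schmitt \cite{GS} found a piecewise $C^1$ expanding map of the interval without an invariant density, and Quas \cite{Q1} found a $C^1$ expanding map of the circle that preserves Lebesgue measure but is not ergodic. From the point of view of Baire category, the failure of Theorem \ref{t:KS} is the rule.

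\begin{theorem}[Quas \cite{Q2} for $d=1$; Avila, Bochi \cite{AB1}]\label{t:generic}
The $C^1$ expanding maps of $\T^d$ that have an absolutely continuous invariant probability measure form a meagre set in the $C^1$ topology.
\end{theorem}

On the circle even more is known. The generic $C^1$ expanding map has no absolutely continuous invariant $\sigma$-finite measure \cite{AB2}, and Lebesgue almost all of its orbits are distributed according to a singular measure \cite{CQ}.

These results do not tell us what to expect from a map chosen at random. The space $C^1(\T^d,\T^d)$ is an abelian Polish group under pointwise addition, so this question can be made precise using the following notion, also known as shyness \cite{HSY}.

\begin{definition}[Christensen, \cite{Ch}]
A subset of an abelian Polish group $\mathcal G$ is \emph{Haar null} if it is contained in a Borel set $B$ for which some Borel probability measure on $\mathcal G$, called a \emph{witness measure}, vanishes on every translate of $B$. A property holds for \emph{almost every} element if the exceptions form a Haar null set.
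\end{definition}

Non-empty open sets are not Haar null, and the expanding maps form such a set. The classical theory covers only a negligible part of it. Indeed, the maps with Dini continuous derivative form a Borel subgroup that is not open, and such a subgroup is Haar null \cite{Ch}. As far as we know, it has remained open whether almost every $C^1$ expanding map behaves as in Theorem \ref{t:KS}, as in Theorem \ref{t:generic}, or in neither way. We settle this problem for tori of all dimensions. Other manifolds are not treated here.

\begin{definition}\label{d:regular}
We call a $C^1$ expanding map $f:\T^d\to\T^d$ \emph{regular} if it preserves a probability measure $\mu$ with the following properties.
\begin{itemize}
\item[(i)] $d\mu=\rho\,dx$, where $\rho\in L^2(\T^d)$ and $\rho>0$ almost everywhere.
\item[(ii)] For every $\alpha\in(0,1]$ and $A>0$ there is a $C$ such that
\[
\left|\int u\cdot(v\circ f^n)\,dx-\int u\,dx\int v\,d\mu\right|\le Cn^{-A}\|u\|_{C^{0,\alpha}}\|v\|_\infty
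\]
for all $n\ge1$, all $\alpha$-H\"older $u$ and all bounded measurable $v$.
\end{itemize}
\end{definition}

Our main result is the following.

\begin{announced}{Theorem \ref{t:main}}
For every $d\ge1$, the expanding maps that are not regular form a Haar null subset of $C^1(\T^d,\T^d)$.
\end{announced}

The perturbations that make a map regular need not be rough, and so need not improve the modulus of continuity of its derivative at all.

\begin{announced}{Theorem \ref{t:smooth}}
Let $f\in C^1(\T^d,\T^d)$ and $r\in\{1,2,\dots,\infty\}$. The set of those $g$ for which $f+g$ is expanding but not regular is Haar null in $C^r(\T^d,\R^d)$.
\end{announced}

In Section \ref{s:application} we derive some consequences. One of them makes no reference to Haar null sets.

\begin{announced}{Corollary \ref{c:small}}
For every $C^1$ expanding map $f$ of $\T^d$ there is a sequence $g_n\to0$ in $C^\infty(\T^d,\R^d)$ such that each $f+g_n$ has an exact invariant probability measure equivalent to Lebesgue measure.
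\end{announced}

Let us outline the proof. We add to $f$ a random series of bump functions of all dyadic sizes. If the bumps of the first $k$ generations are kept fixed and the others are resampled at each iteration, we obtain a Markov chain. The continuity of $Df$ alone gives bounds of the form $2^{o(k)}$ for its densities and its mixing time (Section \ref{s:witness}). These bounds diverge, so they do not produce an invariant density. However, the $L^2$ norm of a density can only grow through the overlaps of the images of different branches of the map. In Section \ref{s:overlap} we prove that the size of these overlaps is a martingale in $k$, up to exponentially small errors. Such errors absorb the factors $2^{o(k)}$, and the theorems follow in Section \ref{s:density}.

Several of the tools have well-known antecedents. Proving absolute continuity by averaging an $L^2$ norm over parameters is the method of Peres and Solomyak \cite{PS}, and Tsujii \cite{T} treated invariant measures by separating the diagonal terms from the overlaps. Kaloshin and Hunt \cite{KH} used the fact that the points of an orbit without close returns can be perturbed independently. The comparison of two walks in one random environment with two independent walks appears, for instance, in the work of Bolthausen and Sznitman \cite{BS}. We do not rely on any result of these papers.

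\section{Preliminaries and notation}

Let $m$ be a probability measure on $\T^d$ with a smooth positive density. For a $C^1$ local diffeomorphism $G$ of $\T^d$, let $J_G$ be its Jacobian with respect to $m$, and let
\[
L_Gu(y)=\sum_{G(x)=y}\frac{u(x)}{J_G(x)}
\]
be its \emph{transfer operator}. It is a positive contraction of $L^1(m)$, and
\[
\int u\cdot(v\circ G)\,dm=\int L_Gu\cdot v\,dm.
\]
The class of regular maps does not change if $dx$ is replaced by $dm$ in Definition \ref{d:regular}. Writing $d\mu=\rho\,dm$, condition (ii) is then equivalent by duality to
\begin{equation}\label{e:rapid}
\Big\|L_f^nu-\rho\int u\,dm\Big\|_1\le Cn^{-A}\|u\|_{C^{0,\alpha}}.
\end{equation}
Since H\"older functions are dense in $L^1$, this implies
\begin{equation}\label{e:L1}
L_f^nu\to\rho\int u\,dm\quad\text{in $L^1$, for every $u\in L^1$.}
\end{equation}

\begin{lemma}\label{l:borel}
The regular maps form a Borel subset of $C^1(\T^d,\T^d)$.
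\end{lemma}
\begin{proof}
For continuous $u$, the function $L_f^nu\in L^1$ depends continuously on the expanding map $f$. So the set of those $f$ for which $L_f^n1$ converges in $L^1$ is Borel, and the limit $\rho_f$, which is an invariant density, is a Borel function of $f$. By \eqref{e:L1} it is the only candidate for $\rho$. Condition (i) defines a Borel subset of $L^1$. Finally, it is enough to test \eqref{e:rapid} for rational $\alpha$ and integer $A$ and, by Fej\'er's theorem, for trigonometric polynomials $u$ with rational coefficients.
\end{proof}

For $f\in C^1(\T^d,\T^d)$ put, using the flat metric,
\[
\omega_f(t)=t+\sup_{|x-y|\le t}\|Df(x)-Df(y)\|,\qquad S_f(n)=\sum_{i=1}^n\omega_f(1/i).
\]
The function $\omega_f$ is increasing and subadditive. For positive integers $n$ and $l$ we have
\begin{equation}\label{e:S}
S_f(n)\ge1,\qquad S_f(ln)\le lS_f(n),\qquad S_f(n)=o(n).
\end{equation}
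We call a non-decreasing sequence of integers $r_k\ge3$ \emph{admissible for $f$} if
\[
r_kS_f(k)=o(k).
\]
Constant sequences are admissible for every $f$. For a given $f$ there is also an admissible sequence tending to infinity. If $g$ is $C^2$, then $\omega_{f+g}\le C\omega_f$, so a sequence that is admissible for $f$ is admissible for $f+g$ as well.

\section{The witness measure}\label{s:witness}

Fix a $C^\infty$ function $\varphi:\R^d\to[0,1]$ that is supported in $(-1,1)^d$ and equals $1$ on $[-1/2,1/2]^d$. For $k\ge1$ and $\nu\in2^{-k}\Z^d/\Z^d$, regard $\varphi_{k,\nu}(x)=\varphi(2^k(x-\nu))$ as a function on $\T^d$. These are the \emph{bumps of generation $k$}. At any point, at most $2^d$ of them are non-zero and at least one equals $1$.

Let $\xi_{k,\nu}$ be independent random vectors, uniformly distributed in $[-1,1]^d$. Given a non-decreasing sequence of integers $r_k\ge3$, set
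\begin{equation}\label{e:series}
\eta_k=2^{-r_kk},\qquad\sigma_k=\eta_k\sum_\nu\xi_{k,\nu}\varphi_{k,\nu},\qquad\sigma=\sum_{k\ge1}\sigma_k.
\end{equation}
Since $\|\sigma_k\|_{C^r}\le C_r2^{(r-r_k)k}$, the series converges in $C^r$, uniformly in the coefficients, whenever $r<\sup_kr_k$. In particular it converges in $C^2$. The law of $\sigma$ will be our witness measure, and most of the paper is devoted to the following statement.

\begin{theorem}\label{t:random}
Let $f\in C^1(\T^d,\T^d)$ and let $(r_k)$ be admissible for $f$. With probability one, if $f+\sigma$ is expanding, then it is regular.
\end{theorem}

We start with a reduction. Write
\[
F=f+\sigma,\qquad F_k=f+\sigma_1+\dots+\sigma_k.
\]
Let $\Omega_k$ be the event that there are a smooth metric and a $\lambda>1$ such that $F$ expands this metric by $\lambda$ for \emph{every} choice of the coefficients of generations greater than $k$. This is an open condition on the first $k$ generations. The events $\Omega_k$ increase, and their union is the event that $F$ is expanding. By Fubini's theorem it is therefore enough to fix a large $k_0$, to freeze the first $k_0$ generations at values for which $\Omega_{k_0}$ holds, and to show that $F$ is almost surely regular.

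We work in this setting until the end of the proof of Theorem \ref{t:random}. Distances and balls are taken in the metric provided by $\Omega_{k_0}$, and $m$ is the normalised volume of this metric. All $L^p$ norms refer to $m$. For $k\ge k_0$, we write $\mathcal F_k$ for the $\sigma$-algebra generated by the first $k$ generations and $\E_k$ for conditional expectation given $\mathcal F_k$. The letters $C$ and $c$ denote positive constants. They may depend on the data just fixed, but never on the remaining coefficients, on a generation or on a time.

Let $\mathcal K$ be the set of all possible values of $F$. It contains $F_k$ for $k\ge k_0$. The maps $G\in\mathcal K$ have a common Lipschitz constant $\Lambda\ge\lambda$, and
\[
1/J_G\le\theta:=\lambda^{-d}<1.
\]
The functions $\log J_G$ have modulus of continuity $C\omega_f$. Each $G\in\mathcal K$ is a covering map, so it lifts to a diffeomorphism of $\R^d$ whose inverse is $\lambda^{-1}$-Lipschitz in the lifted metric. If $G(x)=G(y)$ and $x\ne y$, then the lifted images differ by a non-zero integer vector, so $\Lambda\dist(x,y)\ge c$. Hence there is a $\delta>0$ such that every $G\in\mathcal K$ is injective on every ball of radius $\delta$.

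An \emph{$n$-composition} is a map $G_n\circ\dots\circ G_1$ with all $G_i\in\mathcal K$. Let $R$ be the diameter of $Q=[0,1)^d$ in the lifted metric.

\begin{lemma}\label{l:distortion}
There is a $C$ such that, with $D_n=e^{CS_f(n)}$, every $n$-composition $H$ and every ball satisfy
\[
D_n^{-1}m\big(B(x,t-R\lambda^{-n})\big)\le L_H\one_{B(x,t)}\le D_n\,m\big(B(x,t+R\lambda^{-n})\big).
\]
In particular, $D_n^{-1}\le L_H1\le D_n$.
\end{lemma}
\begin{proof}
Pull back the integer translates of $Q$ by a lift of $H$ and project them to $\T^d$. We obtain a partition of $\T^d$ into tiles $T$ of diameter at most $R\lambda^{-n}$, each of which is mapped bijectively onto $\T^d$ by $H$. The images of two points of $T$ under the first $n-i$ factors of $H$ are at distance at most $R\lambda^{-i}\le C/i$. So the oscillation of $\log J_H$ on $T$ is at most $CS_f(n)$. As $\int_TJ_H\,dm=1$, we get
\[
D_n^{-1}m(T)\le1/J_H\le D_nm(T)\quad\text{on }T.
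\]
Summing over the tiles contained in $B(x,t)$ gives the lower bound, and summing over the tiles meeting it gives the upper bound.
\end{proof}

\begin{lemma}\label{l:periodic}
If $H$ is a $q$-composition, $q\ge1$ and $0<\varepsilon\le1$, then
\[
m\{x:\dist(H(x),x)\le\varepsilon\}\le C(\Lambda^q\varepsilon)^d.
\]
\end{lemma}
\begin{proof}
Let $\tilde H$ be a lift of $H$. If $x\in Q$ represents a point of the set, then $\dist(\tilde H(x),x+e)\le\varepsilon$ for some $e\in\Z^d$. Then $x$ is within $\varepsilon/(\lambda-1)$ of the unique fixed point of the contraction $y\mapsto\tilde H^{-1}(y+e)$. Since $\tilde H(Q)$ has diameter at most $R\Lambda^q$, at most $C\Lambda^{dq}$ vectors $e$ can occur.
\end{proof}

We now introduce the Markov chains. For $k\ge k_0$, let $p_k(x,\cdot)$ be the density, with respect to $m$, of the conditional law of $F(x)$ given $\mathcal F_k$. We claim that it is continuous and that, for $\eta=\eta_{k+1}$,
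\begin{equation}\label{e:kernel}
C_1^{-1}\eta^{-d}\one_{B(F_k(x),\eta/C_1)}\le p_k(x,\cdot)\le C_1\eta^{-d}\one_{B(F_k(x),C_1\eta)}
\end{equation}
with a constant $C_1$. Indeed, the coordinates of $\sum_{i>k}\sigma_i(x)$ are independent. Each has the form $\eta(U+Y)$, where $U$ is uniform in $[-1,1]$, the variable $Y$ is independent of $U$, and $|Y|\le2^{d+1}$. Being a sum of independent centred uniform variables, $Y$ has a symmetric unimodal density, so $\mathbb P(|Y|\le1/2)\ge2^{-d-2}$. The density of $U+Y$ at $t$ equals $\frac12\mathbb P(|Y-t|\le1)$. It is continuous, at most $1/2$ everywhere, and at least $2^{-d-3}$ for $|t|\le1/2$. This proves \eqref{e:kernel}.

Define
\[
P_ku(y)=\int p_k(x,y)u(x)\,dm(x).
\]
For a fixed function $u$ we have $P_ku=\E_kL_Fu$. Consequently $P_k^n$ is the average of the operators $L_H$ over $n$-compositions $H$ whose factors are independent and have the conditional law of $F$ given $\mathcal F_k$. In particular, the bounds of Lemma \ref{l:distortion} hold with $P_k^n$ in place of $L_H$. They hold at every point, because $P_ku$ is continuous for every $u\in L^1$.

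\begin{lemma}\label{l:chain}
There is a deterministic non-decreasing sequence $K_k\ge2$ with $\log K_k=o(k)$ such that the following hold for all $k\ge k_0$, all $s\ge0$ and all values of the coefficients.
\begin{itemize}
\item[(a)] $P_k^s1\le K_k$.
\item[(b)] $P_k^s\one_{B(x,t)}\le CK_k(t+\lambda^{-s})^d$ for every ball $B(x,t)$.
\item[(c)] There is an $\mathcal F_k$-measurable probability density $\pi_k$ with $P_k\pi_k=\pi_k$ and $K_k^{-1}\le\pi_k\le K_k$, and every bounded $u$ satisfies
\[
\Big\|P_k^su-\pi_k\int u\,dm\Big\|_\infty\le6K_ke^{-s/K_k^2}\|u\|_\infty.
\]
\end{itemize}
\end{lemma}
\begin{proof}
Let $N$ be the least positive integer with $R\lambda^{-(N-1)}\le\eta_{k+1}/(2C_1)$. Then $N\le Cr_{k+1}(k+1)$. By \eqref{e:S} and admissibility,
\[
N=o(k^2),\qquad\log D_N\le Cr_{k+1}S_f(k+1)=o(k).
\]
The kernel of $P_k^N$ is $P_k^{N-1}\big(p_k(x,\cdot)\big)(y)$. By \eqref{e:kernel} and Lemma \ref{l:distortion} it lies between $(CD_N)^{-1}$ and $CD_N$. So we can choose $K=K_k\ge\max\{2,N,D_N\}$, non-decreasing in $k$ and with $\log K_k=o(k)$, such that this kernel lies between $K^{-1}$ and $K$.

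For $s<N$, parts (a) and (b) follow from Lemma \ref{l:distortion}. For $s\ge N$ they follow from $\|P_k^su\|_\infty\le K\|u\|_1$.

By the lower bound on the kernel, $P_k^N$ contracts the $L^1$ norm of functions of mean zero by the factor $1-1/K$. Hence it fixes a unique probability density $\pi_k$. By uniqueness $P_k\pi_k=\pi_k$, and clearly $K^{-1}\le\pi_k\le K$. For $s\ge N$ the left-hand side in (c) is at most
\[
2K(1-1/K)^{\lfloor s/N\rfloor-1}\|u\|_\infty\le6Ke^{-s/K^2}\|u\|_\infty.
\]
For $s<N$ it is at most $2K\|u\|_\infty$ by (a), which suffices because $s/K^2\le1/2$. Finally, $\pi_k=\lim_sP_k^s1$ is $\mathcal F_k$-measurable.
\end{proof}

\section{Overlaps of different branches}\label{s:overlap}

For bounded real functions $u$ and $w$ put
\[
X_k(u,w)=\iiint_{\dist(x,y)\ge\delta}u(x)w(y)\,p_k(x,z)p_k(y,z)\,dm(x)\,dm(y)\,dm(z).
\]
This is the part of $\int P_ku\cdot P_kw\,dm$ that comes from pairs of distant points. By Lemma \ref{l:chain}(a),
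\begin{equation}\label{e:crude}
|X_k(u,w)|\le\int P_k|u|\cdot P_k|w|\,dm\le K_k\|u\|_\infty\|w\|_\infty.
\end{equation}
The remaining part is a strict contraction.

\begin{lemma}\label{l:energy}
For every bounded real $u$ we have $\|P_ku\|_2^2\le\theta\|u\|_2^2+X_k(u,u)$.
\end{lemma}
\begin{proof}
Every $G\in\mathcal K$ is injective on $B(x,\delta)$, so $L_G\one_{B(x,\delta)}\le\theta$. Therefore $P_k\one_{B(x,\delta)}\le\theta$. Using $u(x)u(y)\le\frac12(u(x)^2+u(y)^2)$ and symmetry, we get
\begin{align*}
\|P_ku\|_2^2-X_k(u,u)&\le\iint u(x)^2p_k(x,z)\,P_k\one_{B(x,\delta)}(z)\,dm(z)\,dm(x)\\
&\le\theta\|u\|_2^2.\qedhere
\end{align*}
\end{proof}

The next proposition is the heart of the proof. Its estimate is uniform in the times $s$ and $t$.

\begin{proposition}\label{p:martingale}
For all $j\ge k_0$, all $s,t\ge0$ and all bounded real $\mathcal F_j$-measurable functions $u$ and $w$,
\[
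\big|\E_jX_{j+1}(P_{j+1}^su,P_{j+1}^tw)-X_j(P_j^su,P_j^tw)\big|\le C2^{-cj}\|u\|_\infty\|w\|_\infty.
\]
\end{proposition}
\begin{proof}
We may assume that $|u|,|w|\le1$. Put $K=K_{j+1}$. Both terms are bounded by $K^3$, by \eqref{e:crude} and Lemma \ref{l:chain}(a), so we may also assume that $j$ is large. Throughout the proof $k$ stands for either $j$ or $j+1$. Let
\[
\beta=\frac{\log\lambda}{4\log\Lambda}\in(0,1/4],\qquad n=\lceil2^{\beta j/4}\rceil.
\]
By Lemma \ref{l:chain} and \eqref{e:crude}, replacing $s$ by $\min\{s,n\}$ and $t$ by $\min\{t,n\}$ changes $X_k(P_k^su,P_k^tw)$ by at most $CK^3e^{-n/K^2}$. This is at most $C2^{-j}$, since $K=2^{o(j)}$. So, after shifting the exponents by one, it is enough to treat
\[
X_k(P_k^{s-1}u,P_k^{t-1}w)\qquad\text{for }1\le s,t\le n+1.
\]

We write this quantity as an integral over two paths with a common endpoint,
\[
x_s\to\dots\to x_1\to z,\qquad y_t\to\dots\to y_1\to z.
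\]
Set $x_0=y_0=z$ and
\[
W_k=\one_{\{\dist(x_1,y_1)\ge\delta\}}\prod_{i=1}^sp_k(x_i,x_{i-1})\prod_{i=1}^tp_k(y_i,y_{i-1}).
\]
Then
\begin{equation}\label{e:paths}
X_k(P_k^{s-1}u,P_k^{t-1}w)=\int u(x_s)w(y_t)\,W_k\,dm^{\otimes(s+t+1)}.
\end{equation}

Let $\ell=C_22^{-j}$, where the constant $C_2$ is so large that the support of every bump of generation $j+1$ has diameter less than $\ell$, and that
\begin{equation}\label{e:step}
p_k(x,x')>0\quad\Longrightarrow\quad\dist(F_j(x),x')\le\ell.
\end{equation}
We say that there is a \emph{collision} if two entries of the list $x_1,\dots,x_s,y_1,\dots,y_t$ are at distance less than $\ell$.

The function $p_{j+1}(x,\cdot)$ depends on the coefficients only through $F_{j+1}(x)$. If there is no collision, different factors of $W_{j+1}$ thus involve disjoint sets of coefficients of generation $j+1$, and so they are independent given $\mathcal F_j$. Moreover, $\E_jp_{j+1}(x,x')=p_j(x,x')$ by the tower property. Hence
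\begin{equation}\label{e:average}
\E_jW_{j+1}=W_j\quad\text{wherever there is no collision.}
\end{equation}
It remains to bound the contribution of the collisions.

\begin{claim}\label{cl:collision}
Fix two entries of the list. For all values of the coefficients, the integral of $W_k$ over the set where these two entries are at distance less than $\ell$ is at most $CK^32^{-\beta j}$.
\end{claim}
\begin{proof}
Write $P=P_k$ and $G=F_j$. Let $I$ be the largest integer with $\Lambda^I\le2^{j/4}$. Then $\ell+\lambda^{-I}\le C2^{-\beta j}$. So Lemma \ref{l:chain} shows that for every ball $B$ of radius $\ell$,
\begin{equation}\label{e:spread}
P^q(\one_B\,P^{q'}1)\le CK^22^{-\beta j}\qquad(q>I,\ q'\ge0).
\end{equation}
By \eqref{e:step} and induction on $q$, wherever $W_k>0$ we have
\begin{equation}\label{e:pseudo}
\dist(G^q(x_i),x_{i-q})\le C\Lambda^q\ell\qquad(0\le q\le i),
\end{equation}
and similarly for the $y_i$. For a sufficiently large constant $C_3$ let
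\[
Z=\{x:\dist(G^q(x),x)\le C_3\Lambda^I\ell\text{ for some }1\le q\le I\}.
\]
Lemma \ref{l:periodic} gives $m(Z)\le C(\Lambda^{2I}\ell)^d\le C2^{-j/2}$.

Up to exchanging the two paths there are five cases. In all but the last one we bound the indicator function in $W_k$ by $1$.

Case 1: the entries are $x_i$ and $x_{i'}$, with $q=i-i'>I$. Integrating over $x_{i'+1},\dots,x_s$ gives
\[
P^q\big(\one_{B(x_{i'},\ell)}P^{s-i}1\big)(x_{i'})\le CK^22^{-\beta j},
\]
by \eqref{e:spread}. The other variables contribute $\int P^{i'}1\cdot P^t1\,dm\le K$.

Case 2: the entries are $x_i$ and $x_{i'}$, with $1\le q=i-i'\le I$. From $\dist(x_i,x_{i'})<\ell$ and \eqref{e:pseudo} we get $\dist(G^q(x_{i'}),x_{i'})\le C\Lambda^q\ell$, so $x_{i'}\in Z$. The integral is therefore at most
\[
\int P^{i'}\big(\one_ZP^{s-i'}1\big)\cdot P^t1\,dm\le K^2m(Z).
\]

Case 3: the entries are $x_i$ and $y_{i'}$, with $i>I$. Integrating over $x_1,\dots,x_s$ gives
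\[
P^i\big(\one_{B(y_{i'},\ell)}P^{s-i}1\big)(z)\le CK^22^{-\beta j}.
\]
The other variables contribute $\int P^t1\,dm=1$.

Case 4: the entries are $x_i$ and $y_{i'}$, with $i'<i\le I$. By \eqref{e:pseudo} for the two paths,
\[
\dist(G^i(x_i),z)\le C\Lambda^i\ell,\qquad\dist(G^{i'}(x_i),z)\le C\Lambda^{i'}\ell.
\]
Hence $\dist(G^{i-i'}(z),z)\le C\Lambda^i\ell$, so $z\in Z$. The integral is at most
\[
\int_ZP^s1\cdot P^t1\,dm\le K^2m(Z).
\]

Case 5: the entries are $x_i$ and $y_i$, with $i\le I$. If $W_k>0$, then \eqref{e:pseudo} gives $\dist(x_1,y_1)\le C\Lambda^I\ell\le C2^{-3j/4}$. For large $j$ this is less than $\delta$, so the indicator function vanishes. Hence the integral is zero.
\end{proof}

There are at most $Cn^2$ pairs of entries. By \eqref{e:paths}, \eqref{e:average} and Claim \ref{cl:collision}, the difference that we have to estimate is at most
\[
Cn^2K^32^{-\beta j}\le CK^32^{-\beta j/2}\le C2^{-\beta j/3}.
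\]
This proves the proposition.
\end{proof}

\section{The invariant density}\label{s:density}

Write $L=L_F$. Summing the errors of Proposition \ref{p:martingale} over all generations, we can pass from the chain $P_k$ to the map $F$ itself.

\begin{lemma}\label{l:transfer}
Let $k\ge k_0$, let $M>0$, and let $u$ and $w$ be real $\mathcal F_k$-measurable functions with $|u|,|w|\le M$. For all $n\ge1$ and $l\ge0$,
\begin{align*}
\E_k\|L^nu-L^{n+l}w\|_2^2\le{}&CM^2\big(K_k^3\theta^{n/2}+2^{-ck}\big)\\
&+CK_k\sup_{s\ge n/2}\|P_k^su-P_k^{s+l}w\|_\infty^2.
\end{align*}
\end{lemma}
\begin{proof}
For $j\ge k$ put $v_{j,s}=P_j^su-P_j^{s+l}w$. Expand $X_j(v_{j,s},v_{j,s})$ into four terms and apply Proposition \ref{p:martingale} to each of them, for the generations $j-1,\dots,k$. Together with \eqref{e:crude} this gives
\[
\E_kX_j(v_{j,s},v_{j,s})\le K_k\|v_{k,s}\|_\infty^2+CM^22^{-ck}.
\]
Since $v_{j,s+1}=P_jv_{j,s}$, iterating Lemma \ref{l:energy} yields
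\begin{equation}\label{e:iterate}
\E_k\|v_{j,n}\|_2^2\le\theta^n\E_k\|v_{j,0}\|_2^2+CM^22^{-ck}+K_k\sum_{s=0}^{n-1}\theta^{n-1-s}\|v_{k,s}\|_\infty^2.
\end{equation}
By Lemma \ref{l:chain}(a) we always have $\|v_{k,s}\|_\infty\le2K_kM$.

First apply \eqref{e:iterate} to the pair $(w,0)$ in place of $(u,w)$, at time $l$. This shows that $\E_k\|P_j^lw\|_2^2\le CK_k^3M^2$, uniformly in $j$ and $l$. For the original pair we thus have $\E_k\|v_{j,0}\|_2^2\le CK_k^3M^2$. Now split the sum in \eqref{e:iterate} at $s=n/2$. We obtain the inequality of the lemma with $v_{j,n}$ in place of $L^nu-L^{n+l}w$.

Finally, fix $n$, $l$ and the coefficients, and let $j\to\infty$. The operator $P_j^n$ is an average of operators $L_H$ in which every factor of $H$ is within $C\eta_{j+1}$ of $F$ in the uniform distance. So
\[
\int\psi\,P_j^nu\,dm\to\int(\psi\circ F^n)\,u\,dm=\int\psi\,L^nu\,dm
\]
for every continuous $\psi$. As $|P_j^nu|\le D_nM$, it follows that $P_j^nu\to L^nu$ weakly in $L^2$. The same applies to $P_j^{n+l}w$. The lemma now follows from the weak lower semicontinuity of the norm and Fatou's lemma.
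\end{proof}

\begin{proof}[Proof of Theorem \ref{t:random}]
By the reduction in Section \ref{s:witness}, we have to show that $F$ is almost surely regular. We do this in three steps.

\begin{claim}\label{cl:existence}
Almost surely, $F$ has an invariant probability density $\rho\in L^2$. For every $A>0$, every $n\ge1$ and every deterministic bounded function $u$,
\begin{equation}\label{e:mean}
\E\Big\|L^nu-\rho\int u\,dm\Big\|_2^2\le C_An^{-A}\|u\|_\infty^2.
\end{equation}
\end{claim}
\begin{proof}
Let $u$ be real with $|u|\le1$, and let $w$ be the constant $\int u\,dm$. Apply Lemma \ref{l:transfer} with $k=k_0+\lceil(A/c)\log_2n\rceil$, where $c$ is the constant of that lemma. Then $2^{-ck}\le n^{-A}$ and $K_k=n^{o(1)}$. By Lemma \ref{l:chain}(c),
\[
\sup_{s\ge n/2}\|P_k^su-P_k^{s+l}w\|_\infty\le12K_ke^{-n/(2K_k^2)}.
\]
Therefore
\begin{equation}\label{e:cauchy}
\E\Big\|L^nu-L^{n+l}1\cdot\int u\,dm\Big\|_2^2\le C_An^{-A}\qquad(l\ge0).
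\end{equation}
Taking $u=1$, we see that $L^n1$ is a Cauchy sequence in $L^2(\mathbb P\otimes m)$. Call its limit $\rho$. Letting $l\to\infty$ in \eqref{e:cauchy} gives \eqref{e:mean}, and complex $u$ are handled by taking real and imaginary parts. Since the bound is summable for $A=2$, almost surely $L^n1\to\rho$ in $L^2(m)$. Hence $\rho$ is a probability density and $L\rho=\rho$.
\end{proof}

\begin{claim}\label{cl:mixing}
Almost surely, $F$ satisfies \eqref{e:rapid} for all $\alpha$ and $A$.
\end{claim}
\begin{proof}
Put $T_nu=L^nu-\rho\int u\,dm$, and let $\chi_e(x)=\exp(2\pi i\,e\cdot x)$ for $e\in\Z^d$. By \eqref{e:mean}, for every positive integer $B$ the random variable
\[
Y_B=\sum_{n\ge1}n^{2B}\sum_{e\in\Z^d}(1+|e|)^{-2d}\|T_n\chi_e\|_2^2
\]
has finite expectation. So almost surely all $Y_B$ are finite. Expanding a smooth $u$ in its Fourier series and using the Cauchy--Schwarz inequality, we get
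\[
\|T_nu\|_2\le CY_B^{1/2}n^{-B}\|u\|_{C^d}.
\]
Now let $\|u\|_{C^{0,\alpha}}\le1$, and let $u_\varepsilon$ be its mollification at scale $\varepsilon\le1$. Then $\|u-u_\varepsilon\|_\infty\le C\varepsilon^\alpha$ and $\|u_\varepsilon\|_{C^d}\le C\varepsilon^{-d}$. The norm of $T_n$ on $L^1$ is at most $2$, so
\[
\|T_nu\|_1\le C\varepsilon^\alpha+CY_B^{1/2}n^{-B}\varepsilon^{-d}.
\]
It remains to take $\varepsilon=n^{-A/\alpha}$ and $B\ge A+Ad/\alpha$.
\end{proof}

\begin{claim}
Almost surely, $\rho>0$ almost everywhere.
\end{claim}
\begin{proof}
Apply Lemma \ref{l:transfer} with $u=w=\pi_k$, $M=K_k$ and $n=k$. The supremum vanishes because $P_k\pi_k=\pi_k$. By Claim \ref{cl:mixing}, almost surely \eqref{e:L1} holds for all integrable functions simultaneously, so $L^{k+l}\pi_k\to\rho$ in $L^1$ as $l\to\infty$. By Fatou's lemma,
\[
\E\|L^k\pi_k-\rho\|_2^2\le CK_k^5\big(\theta^{k/2}+2^{-ck}\big).
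\]
On the other hand, $L^k\pi_k\ge(K_kD_k)^{-1}$ by Lemmas \ref{l:distortion} and \ref{l:chain}(c). Consequently
\[
\E\,m\{\rho=0\}\le CK_k^7D_k^2\big(\theta^{k/2}+2^{-ck}\big).
\]
Both $\log K_k$ and $\log D_k$ are $o(k)$, so the right-hand side tends to zero as $k\to\infty$.
\end{proof}

The three claims show that $F$ is almost surely regular.
\end{proof}

The two main theorems follow at once.

\begin{theorem}\label{t:main}
For every $d\ge1$, the expanding maps that are not regular form a Haar null subset of $C^1(\T^d,\T^d)$.
\end{theorem}
\begin{proof}
This set $\mathcal N$ is Borel by Lemma \ref{l:borel}. Take $r_k=3$ in \eqref{e:series}. This sequence is admissible for every $f$, so Theorem \ref{t:random} gives $\mathbb P(f+\sigma\in\mathcal N)=0$ for every $f\in C^1(\T^d,\T^d)$. Thus the law of $\sigma$ modulo $\Z^d$ is a witness measure for $\mathcal N$.
\end{proof}

\begin{theorem}\label{t:smooth}
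Let $f\in C^1(\T^d,\T^d)$ and $r\in\{1,2,\dots,\infty\}$. The set of those $g$ for which $f+g$ is expanding but not regular is Haar null in $C^r(\T^d,\R^d)$.
\end{theorem}
\begin{proof}
The set is Borel, being a continuous preimage of $\mathcal N$. If $r$ is finite, take $r_k=r+2$. If $r=\infty$, take a sequence that is admissible for $f$ and tends to infinity. In both cases the law of $\sigma$ is a Borel probability measure on $C^r(\T^d,\R^d)$, and $(r_k)$ is admissible for $f+g$ for every $g$ in this space. By Theorem \ref{t:random}, applied to the maps $f+g$, this law is a witness measure.
\end{proof}

\section{An application: typical orbits, measure and category}\label{s:application}

We first spell out what regularity means for the orbits. The last assertion below excludes invariant Cantor sets of positive measure, the analogues of Bowen's horseshoe \cite{Bo}.

\begin{corollary}\label{c:orbits}
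Let $f$ be regular, as is the case for almost every $C^1$ expanding map of $\T^d$. Then $f$ has a unique absolutely continuous invariant probability measure $\mu$. This measure is exact, hence mixing, and the orbit of Lebesgue almost every point is equidistributed with respect to it. Every closed set $E\ne\T^d$ with $f(E)\subset E$ has Lebesgue measure zero.
\end{corollary}
\begin{proof}
Uniqueness follows from \eqref{e:L1}. Suppose that for every $n$ we have $B=f^{-n}(B_n)$ with a measurable set $B_n$. The function $u=\rho\cdot(\one_B-\mu(B))$ has mean zero, so
\[
\mu(B)(1-\mu(B))=\int u\cdot(\one_{B_n}\circ f^n)\,dm\le\|L_f^nu\|_1\to0.
\]
Thus $\mu$ is exact. It is equivalent to Lebesgue measure, so Birkhoff's theorem gives the equidistribution. Finally, $\mu(E)\in\{0,1\}$ by ergodicity, and $\mu(E)<1$ since the complement of $E$ is non-empty and open.
\end{proof}

\begin{corollary}\label{c:small}
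For every $C^1$ expanding map $f$ of $\T^d$ there is a sequence $g_n\to0$ in $C^\infty(\T^d,\R^d)$ such that each $f+g_n$ has an exact invariant probability measure equivalent to Lebesgue measure.
\end{corollary}
\begin{proof}
The map $f+g$ is expanding for all $g$ near $0$, and Haar null sets have empty interior. Apply Theorem \ref{t:smooth} with $r=\infty$, and then Corollary \ref{c:orbits}.
\end{proof}

Combining Theorems \ref{t:generic} and \ref{t:main}, we see that measure and category give opposite answers.

\begin{corollary}
Among the $C^1$ expanding maps of $\T^d$, those with an absolutely continuous invariant probability measure form a meagre set, and those without one form a Haar null set.
\end{corollary}

\section{Open problems}

Our witness measure uses infinitely many parameters. We do not know whether finitely many would do.

\begin{question}
Let $f$ be a $C^1$ expanding map of the circle. Does $f+t$ have an absolutely continuous invariant probability measure for Lebesgue almost every $t$?
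\end{question}

In the $C^2$ case the invariant density is continuous and the convergence to it is exponential. Our proof gives neither.

\begin{question}
Does almost every $C^1$ expanding map have a bounded invariant density? Can $n^{-A}$ in Definition \ref{d:regular} be replaced by an exponential rate for almost every such map?
\end{question}

Finally, Robinson and Young \cite{RY} constructed a $C^1$ Anosov diffeomorphism whose invariant foliations are not absolutely continuous.

\begin{question}
Do the Anosov diffeomorphisms of $\T^d$ whose stable foliation is not absolutely continuous form a Haar null subset of $C^1(\T^d,\T^d)$?
\end{question}

\end{document}
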